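\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}

\def\R{\mathbb R}
\def\HH{\mathbb H}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\mathop{\rm div}}
\newcommand{\supp}{\mathop{\rm supp}}
\newcommand{\pf}{\noindent{\bf Proof\,:} }
\newcommand{\pfof}[1]{\noindent{\bf Proof of #1\,:} }
\newcommand{\epf}{{\hfill$\Box$}\bigskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Existence and stability of minimizers of the ADM mass
for rotating stars in general relativity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Hartle and Sharp \cite{HS} and Bardeen \cite{Ba} characterized rotating
relativistic stars as critical points of the total mass. In Newtonian gravity
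the corresponding functional is known to have a minimizer. In general relativity
this has been an open problem, which we solve for matter with a prescribed
angular momentum per particle. We show that the ADM mass attains its absolute
minimum $M$ among axisymmetric maximal data of angular momentum $J$, provided that
the matter is bound and $J\ge 32M^2$. No obstacle is imposed on the data.
The minimizers are regular stationary solutions of the Einstein-Euler or the
Einstein-Vlasov system, and the set of minimizers is nonlinearly stable under
axisymmetric perturbations, conditionally and in a weak distance.
For polytropes with $4/3<\gamma\le 2$ and for the degenerate Fermi gas,
every pair $(M,J)$ with $J\ge 32M^2$ occurs. The field need not be weak:
for large $M$ the minimizers have arbitrarily large redshift and contain ergoregions.
The main new tool is a maximum principle which keeps the matter away from the axis.
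\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

The Einstein-Euler and the Einstein-Vlasov system describe a self-gravitating
fluid and a self-gravitating collisionless gas in general relativity.
A rotating star, or star cluster, in equilibrium is modelled by a stationary,
axisymmetric and asymptotically flat solution. Such solutions were obtained by
perturbing spherical Newtonian states in \cite{He,Ma} for fluids and in \cite{AKR}
for Vlasov matter. Strongly relativistic examples are the explicit disc of dust
\cite{NM} and the numerical tori of \cite{AAL}. A survey of open problems for
Vlasov matter is given in \cite{AA}, where it is also suggested that highly
relativistic solutions with $J>M^2$ are stable in axisymmetry.

On physical grounds one expects that a given amount of rotating matter has a state
of least energy, and that this state is a stable star. In Newtonian gravity existence
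is the theorem of Auchmuty and Beals \cite{AB}. Stability was deduced from the
minimizing property in \cite{LS}, see also \cite{GR} for the kinetic case.
In general relativity the variational principle goes back to \cite{HS,Ba},
but we know of no proof that the mass of rotating matter has a minimizer.
The difficulty is that the energy of matter can be redshifted away.
In vacuum, Dain \cite{Da} proved that the extreme Kerr data minimize the mass.

For non-rotating, spherically symmetric Vlasov matter, Andr\'easson and Kunze
\cite{AK} found minimizers of Wolansky's particle number-Casimir functional \cite{Wo}.
Andr\'easson and Martinson \cite{AM} corrected the range of exponents and showed that
these minimizers are static solutions if the compactness is small. In that problem
an obstacle is indispensable, since otherwise the functional is unbounded from below.

In the present work we carry the method of \cite{AK} over to rotating matter.
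We take from it the following ideas. The mass is treated as a linear functional of a free
distribution which determines the metric. Velocities are rearranged at a fixed
macroscopic density. A cap on the density provides local compactness. Finally, scaling and a
binding-energy condition prevent a loss of matter at infinity. What is new in the
rotating case is that the cap can be removed altogether.

We now set up the problem, in units where $G=c=1$. We consider two matter models.
\begin{itemize}
\item[(F)] A barotropic fluid. Its particle density $n=n(h)$ is a locally H\"older
continuous function of the enthalpy per particle $h$. We assume that $n=0$ for $h\le 1$,
that $0<n\le Ch^{d-1}$ for $h>1$ and some $d$, and that $n(h)/h$ is non-decreasing,
i.e., sound is not faster than light. The pressure is $\pi_0(h)=\int_1^h n$ and the
proper energy density is $nh-\pi_0$. The momentum per particle is $hu$, where $u$ is
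the four-velocity.
\item[(V)] Vlasov matter of unit rest mass, with distribution function $0\le f\le 1$.
\end{itemize}
In axisymmetry the angular momentum $L$ of a particle ($L=hu_\varphi$ in case (F))
is conserved. We say that the matter is of \emph{type} $\ell$ if $0\le L\le\ell$
for all particles. If the total angular momentum is $J$, then the particle number
is at least $J/\ell$, with equality if $L\equiv\ell$. The latter is the standard rotation
law for relativistic fluid tori \cite{FM}.

Let $\HH=\{x=(\rho,z):\rho>0\}$. The symbols $\nabla$, $\dv$, $\Delta$ and $\int$ refer
to the flat half plane, and $\Delta_3=\Delta+\rho^{-1}\partial_\rho$.
By \emph{Brill data} we mean axisymmetric maximal initial data on $\R^3$ with a $C^2$ metric
\begin{equation}\label{brill}
 e^{2a}(d\rho^2+dz^2)+X(d\varphi+A)^2,\qquad X=\rho^2e^{-2U},\quad a=\alpha-U,
\end{equation}
and a $C^1$ second fundamental form $K$. Here $A$ is a one-form on $\HH$, the functions $U$
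and $\alpha$ are $C^2$ up to the axis, and $\alpha=0$ on the axis. We require that
$U,\alpha,\rho A={\cal O}(|x|^{-\tau})$ and $K={\cal O}(|x|^{-\tau-1})$ for some $\tau>1/2$,
with a gain of one power for each derivative. The matter is bounded and has compact
support in $\HH$. For axisymmetric asymptotically flat metrics on $\R^3$ with enough
decaying derivatives, the form (\ref{brill}) is only a choice of coordinates \cite{Ch}.

Let $E(j,k)$ be the least energy density that the matter can have at a point, if its
azimuthal momentum density is $j\ge 0$ and the azimuthal momentum of each particle
lies in $[0,k]$. This function is computed in Section \ref{rearr}.
Let $G$ be the Dirichlet Green's function of $-\Delta$ on $\HH$, and put
\[ \Gamma(x,x')=\frac{G(x,x')}{\rho'},\qquad
 {\cal G}\mu=\int\Gamma(\cdot,x')\,d\mu(x'),\qquad
 {\cal L}U=2\int\partial_{\rho'}\Gamma(\cdot,x')\,U(x')\,dx'. \]
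We write ${\cal H}$ for the axisymmetric functions in $\dot H^1(\R^3)\subset L^6(\R^3)$.

A \emph{state} $(U,Y,q,\mu)$ consists of a function $U\in{\cal H}$, a vector field $Y$ on $\HH$,
an angular momentum density $q\ge 0$, and a finite measure $\mu$ on $\overline\HH$,
the mass distribution. It determines the quantities
\[ b={\cal L}U+4{\cal G}\mu,\qquad \alpha=b+2U,\qquad
 j=\frac{q}{2\pi e^{2a}X},\qquad k=\frac{\ell}{\sqrt X}, \]
\[ w=w_f+w_m,\qquad w_f=\frac\rho4\Big(|\nabla U|^2+\frac{|Y|^2}{X^2}\Big),\qquad
 w_m=2\pi\rho\,e^{2a}E(j,k), \]
and it has to satisfy the constraints
\begin{equation}\label{constr}
 \mu\ge w\,dx,\qquad
 \int Y\cdot\nabla\phi=-4\int q\phi\quad\mbox{for all }\phi\in C_0^\infty(\R^2).
\end{equation}
Its mass is $m=\mu(\overline\HH)$. With $Q_\sigma=[1/\sigma,\sigma]\times[-\sigma,\sigma]$
and $\sigma\ge 1$, the capped class is
\[ {\cal A}_\sigma(J,\ell)=\Big\{\mbox{states with }\textstyle\int q=J,\;\;
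 q\le\sigma{\bf 1}_{Q_\sigma},\;\;U\ge-\sigma\Big\}. \]
We minimize over the union of all these classes:
\[ {\cal A}(J,\ell)=\bigcup_\sigma{\cal A}_\sigma(J,\ell),\qquad
 I=I(J,\ell)=\inf_{{\cal A}(J,\ell)}m. \]
All Brill data of type $\ell$ and angular momentum $J$ belong to ${\cal A}(J,\ell)$,
and $m$ is their ADM mass; see Lemma \ref{data}.

\begin{definition}
The binding-energy condition (BEC) holds if $I(J,\ell)<J/\ell$.
\end{definition}

The paper is organized as follows. Section \ref{main} states the results.
Section \ref{rearr} deals with the rearrangement in $v$-space, and Section \ref{states}
with general properties of states. A variational inequality for the capped problem
is derived in Section \ref{varin}, and Section \ref{apriori} contains estimates
that do not depend on the cap. Existence, stationarity and stability are proved
in Sections \ref{exist}, \ref{stat} and \ref{stab}. In Section \ref{becsect} we verify (BEC).
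Some technical results are collected in Section \ref{tech}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Main results and ideas of proofs}\label{main}

The first result is a relativistic version of the theorem of Auchmuty and Beals.

\begin{theorem}\label{thm1}
Consider (F) or (V). Let $J,\ell>0$ be such that (BEC) holds and $J\ge 32I^2$.
Then $I$ is attained. Every minimizer is the slice $t=0$ of an asymptotically flat solution
\begin{equation}\label{metric}
 -N^2dt^2+X(d\varphi-\omega\,dt)^2+e^{2a}(d\rho^2+dz^2)
\end{equation}
of the Einstein-Euler, respectively Einstein-Vlasov, system on $\R\times\R^3$, with coefficients
independent of $t$ and $\varphi$, ADM mass $I$ and angular momentum $J$.
The metric is $C^{2,\vartheta}$ for some $\vartheta>0$ and smooth outside the matter,
$\inf N>0$, and the matter has compact support in $\HH$. There is $\Omega\in\,]0,I/J]$ such that
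\[ hu_\varphi=\ell,\;\;-hu_t=\ell\Omega\quad\mbox{in case (F)},\qquad
 f={\bf 1}_{\{{\cal E}\le\Omega L,\;L\le\ell\}}\quad\mbox{in case (V)}, \]
where ${\cal E}$ is the particle energy. All Brill data of type $\ell$ and
angular momentum $J$ have ADM mass at least $I$.
\end{theorem}

To state the stability result, let
$\|q\|_*=\sup\{\int\phi q:|\phi|\le 1,\,|\nabla\phi|\le 1\}$.
The set of minimizers is invariant under translations in $z$.

\begin{theorem}\label{thm2}
In the setting of Theorem \ref{thm1}, for every $\eps>0$ there is $\delta>0$ with
the following property. If Brill data are of type $\ell+\delta$, have ADM mass at most $I+\delta$,
and have angular momentum in $[J-\delta,J+\delta]$, then $\|q-q_0\|_*<\eps$ for
the density $q_0$ of some minimizer.
\end{theorem}

The three hypotheses are conserved by the evolution. Thus the conclusion holds
on all slices of a foliation of the development by Brill data, for as long as such a foliation exists.
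The third result shows which stars are obtained.

\begin{theorem}\label{thm3}
\begin{itemize}
\item[(a)] Consider (F) and assume that $n(h)/(h-1)^3\to\infty$ as $h\downarrow 1$.
Then (BEC) always holds, and for all $M>0$ and $J\ge 32M^2$ there is an $\ell$ with $I(J,\ell)=M$.
\item[(b)] Consider (F) or (V), and fix $\Lambda\ge 32$ and $\eps\in\,]0,1[$. If $M$ is large
and $J=\Lambda M^2$, then there is an $\ell\le\eps J/M$ with $I(J,\ell)=M$.
The minimizers satisfy $N\le\eps$ on the support of the matter.
If $\eps<e^{-18}$, then they contain an ergoregion.
\end{itemize}
\end{theorem}

Part (a) covers the polytropes $\pi_0=Cn^\gamma$ with $4/3<\gamma\le 2$ and the degenerate
Fermi gas $n=C(h^2-1)^{3/2}$. By part (b), an ergoregion is compatible with being
a state of least mass in axisymmetry. This does not conflict with Friedman's
instability \cite{Fr}, which is not axisymmetric.

Let us also say what is not proved. The constant $32$ is not optimal. The extreme Kerr
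solution suggests the condition $J>I^2$, which we have not reached. Other rotation
laws are not treated, and we do not show that a minimizer is unique or has connected support.
Theorem \ref{thm2} controls only $q$, and it does not assert global existence.

The proofs go as follows. On ${\cal A}_\sigma$ a minimizer exists by lower semicontinuity.
It satisfies a variational inequality, in which $N$ and $\omega$ arise as Lagrange multipliers.
The multiplier $\Omega$ of the angular momentum is essentially bounded by $m/J$, due to scaling.
The central observation concerns the Killing field $\partial_t+\Omega\partial_\varphi$.
It is spacelike in the matter, whereas the function
\[ \Xi=\frac{N^2}{X}-(\Omega-\omega)^2, \]
which is positive where that field is timelike, obeys a minimum principle. The obstacles contribute with
the favourable sign. If $J\ge 32m^2$, then an energy estimate gives a cylinder of radius at least $m$
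on which $\Xi>0$, and so this cylinder contains no matter. Outside the cylinder
the problem is two-dimensional and subcritical, and we obtain bounds that are independent of $\sigma$.
Then (BEC) and scaling exclude that the matter spreads out or splits.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Rearrangement in $v$-space}\label{rearr}

We use an orthonormal frame whose third vector is azimuthal, and we write
$\langle v\rangle=\sqrt{1+|v|^2}$. For $y\ge y_0(k)=\sqrt{1+k^{-2}}$ define
\[ P(y,k)=\pi_0\big(k\sqrt{y^2-1}\big)\quad\mbox{(F)},\qquad
 P(y,k)=\int_{0\le v_3\le k}(yv_3-\langle v\rangle)_+\,dv\quad\mbox{(V)}, \]
and put $P=0$ for $y\le y_0$. For $y\ge y_0$ we have
\[ P_y=\frac{n(h)}{h}\,k^2y,\;\;h=k\sqrt{y^2-1}\quad\mbox{(F)},\qquad
 P_y=\pi\int_0^k\tau\,(y^2\tau^2-1-\tau^2)_+\,d\tau\quad\mbox{(V)}. \]
Thus $P$ has locally H\"older continuous first derivatives. Moreover, $P_y$ is non-decreasing in $k$
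and increases strictly from $0$ to $\infty$ on $[y_0,\infty[$.
Let $y=y(j,k)\ge y_0$ be the solution of $P_y=j$. It is continuous,
increasing in $j$ and non-increasing in $k$.

\begin{lemma}\label{matter}
We have $E(j,k)=\max_{y'}\,(y'j-P(y',k))=yj-P(y,k)$, where $y'\ge y_0$. In particular $E$ is $C^1$,
convex in $j$, and $E_j=y$. The least energy is attained by matter with meridional pressure
$p=P(y,k)$ and an azimuthal pressure $S$ such that
\begin{equation}\label{ident}
 E+p=yj,\qquad kE_k=S-E-2p,\qquad 0\le p,\,S,\,j\le E\le yj\le C(ky)^d
\end{equation}
for some $d$. If $j>0$, then $S>0$.
\end{lemma}
\pf (V) If $0\le f\le 1$ is supported in $0\le v_3\le k$, then
$\int(y'v_3-\langle v\rangle)f\,dv\le P(y',k)$ for all $y'$. Equality holds for $y'=y$ and
$f={\bf 1}_{\{\langle v\rangle\le yv_3,\,v_3\le k\}}$, whose momentum density is $P_y=j$.
For this $f$, integration by parts in $v_1$ and in $v_3$ gives $\int v_1^2f/\langle v\rangle\,dv=P$
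and $kP_k=P+yj-S$, where $S=\int v_3^2f/\langle v\rangle\,dv$.
Since $E_k=-P_k$, the identities follow. The inequalities hold with $d=4$, as $|v|\le ky$ on $\supp f$.

(F) Let the fluid have enthalpy $h$ and four-velocity $(u^0,\vec u)$. Put $c=h|\vec u|$ and
$k'=hu_3\in[0,k]$, so that $j=nu^0k'$. The function $H\mapsto\pi_0(\sqrt{H^2-c^2})$,
extended by zero, is convex, and its derivative at $H=hu^0$ is $nu^0$. Hence the energy density is
\[ nh(u^0)^2-\pi_0(h)=\max_H\big(nu^0H-\pi_0(\sqrt{H^2-c^2})\big)\ge y'j-P(y',k), \]
as is seen by taking $H=k'y'$. Equality holds for $y'=y$ and the azimuthal flow with
speed $1/y$ and $h=k\sqrt{y^2-1}$. For this flow $hu_3=k$, $S=p+j/y$ and $kP_k=nh=yj-j/y$,
which gives the identities. Since $n/h$ is non-decreasing, $2\pi_0\le nh$.
Therefore $p\le S\le E$, and $E\ge y_0j\ge j$ by convexity. Finally, $yj=(n/h)(ky)^2$ and $1\le h\le ky$.
\epf

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
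\section{Properties of states}\label{states}

\begin{lemma}\label{data}
Brill data of type $\ell$ and angular momentum $J$ define a state in ${\cal A}(J,\ell)$
whose mass is the ADM mass.
\end{lemma}
\pf Let $j$ be the azimuthal momentum density and $q=2\pi e^{2a}Xj$. Let $Y$ be $\sqrt X$ times
the restriction of $K(\partial_\varphi,\cdot)$ to the horizontal lifts of $\partial_\rho,\partial_z$.
With the appropriate sign, the momentum constraint is $\dv Y=4q$, and $Y$ vanishes on the axis.
Also $e^{2a}|K|^2\ge 2|Y|^2/X^2$. Put $\tilde w=\frac\rho4(2\Delta_3U-\Delta\alpha)$.
Brill's formula \cite{Br,Ch} states that $\int\tilde w$ is the ADM mass and that
$\tilde w\ge\frac\rho4(|\nabla U|^2+\frac12e^{2a}R)$, where $R$ is the scalar curvature.
Now $\alpha=G[-\Delta\alpha]=2U+{\cal L}U+4{\cal G}\tilde w$ by Lemma \ref{kernel}.
The Hamiltonian constraint and the definition of $E$ give $\tilde w\ge w$. So we can take $\mu=\tilde w\,dx$.
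\epf

We regard $w_m=2\pi\rho\,e^{2b+2U}E\big(qe^{-2b}/(2\pi\rho^2),\,\ell e^U/\rho\big)$
as a function of $(b,U,q)$. With $V=16\pi e^{2a}p$, (\ref{ident}) yields
\begin{equation}\label{deriv}
 \partial_bw_m=-\frac{\rho V}4,\qquad \partial_Uw_m=2\pi\rho\,e^{2a}(E+S-2p),\qquad
 \partial_qw_m=\frac{\rho y}{X}.
\end{equation}
In ${\cal A}_\sigma$ we have $b\ge{\cal L}U\ge-C$ on $Q_\sigma$, by Lemma \ref{kernel}.
Hence on $Q_\sigma$ the function $j$ is bounded above, $k$ is bounded below, $y$ is bounded, and
\begin{equation}\label{dom}
 \frac{\rho V}8\le w_m\le\frac{\rho yq}{X}\le Ce^{2U}{\bf 1}_{Q_\sigma}.
\end{equation}
Here $C$ depends on $\sigma$, $\ell$ and a bound for $U$ in ${\cal H}$.
By (T1) of Section \ref{tech}, the right-hand side is in $L^t$ for all $t<\infty$.

Lemma \ref{lin} associates to $V$ a positive function $W=\rho B$ with $\Delta W=VW$. We put
\[ N=e^\nu=Be^U,\qquad s=\frac WX=\frac N{\sqrt X},\qquad
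 \kappa=\frac{2W|Y|^2}{X^2}+4\pi We^{2a}(E+S+2p). \]

\begin{lemma}\label{reduce}
Let $(U,Y,q)$ satisfy the conditions in the definition of some ${\cal A}_\sigma$ that do not involve $\mu$,
and let $\int w_f<\infty$.
\begin{itemize}
\item[(a)] There is a measure $\mu_0$ with $\mu_0=w\,dx$. Every other $\mu$ with $\mu\ge w\,dx$
has larger mass. We denote the mass of $\mu_0$ by $m(U,Y,q)$.
\item[(b)] Let $\phi\in{\cal H}\cap L^\infty$. Let $\hat q$ be bounded with compact support in $\HH$,
and $q+t\hat q\ge 0$ for small $t>0$. Let $\dv Z=4\hat q$ in the sense of (\ref{constr}), and
$\int\rho|Z|^2/X^2<\infty$. Then the right derivative of $m(U+t\phi,Y+tZ,q+t\hat q)$ at $t=0$ is
\[ \frac12\int(W\nabla\nu\cdot\nabla\phi+\kappa\phi)+\frac12\int\frac{W\,Y\cdot Z}{X^2}+\int sy\,\hat q. \]
\end{itemize}
\end{lemma}
\pf (a) Consider the map that sends $g$ to $w_m$, evaluated at $b={\cal L}U+4{\cal G}(w_f+g)$.
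By (\ref{dom}) it maps the set $\{0\le g\le Ce^{2U}{\bf 1}_{Q_\sigma}\}\subset L^2$ into itself.
It is continuous and compact, since ${\cal G}:L^2(Q_\sigma)\to C(Q_\sigma)$ is compact.
Schauder's theorem gives $\mu_0$. Next let $\mu=w\,dx+\xi$ with $\xi\ge 0$. By (\ref{deriv}),
\[ \mu-\mu_0+\rho\tilde V\,{\cal G}(\mu-\mu_0)\,dx=\xi, \]
where $\tilde V\ge 0$ is the average of $V$ between the two values of $b$.
By Lemma \ref{lin} the masses differ by $\int\tilde B\,d\xi$ with $\tilde B>0$, and $\xi=0$ implies $\mu=\mu_0$.

(b) Let $\mu_t$ be the measure from (a) for the perturbed triple. Let $\xi_t$ be the
change of $w$ under the perturbation when ${\cal G}\mu_0$ is kept fixed. As before,
\[ \mu_t-\mu_0+\rho V_t\,{\cal G}(\mu_t-\mu_0)\,dx=\xi_t\,dx, \]
so that the masses differ by $\int B_t\xi_t$. By (\ref{dom}) and dominated convergence, $\xi_t/t$ converges in $L^1$.
Lemma \ref{lin} gives ${\cal G}(\mu_t-\mu_0)\to 0$ in $L^1_{\rm loc}$. Hence $V_t\to V$ in $L^2$
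and $B_t\to B$ uniformly. Due to (\ref{deriv}), the terms with $Z$ and $\hat q$ are as claimed.
The terms with $\phi$ are
\[ \frac12\int\Big(W\nabla U\cdot\nabla\phi+(\kappa-VW)\phi\Big)-\frac14\int VW{\cal L}\phi. \]
From $B(x')=1-\int\Gamma(x,x')(VW)(x)\,dx$ we get $-\frac14\int VW{\cal L}\phi=\frac12\int\phi\,\partial_\rho B$.
It remains to use $\dv(W\nabla\log B)=VW-\partial_\rho B$.
\epf

The next lemma is the analogue of the scaling property in \cite{AK}.

\begin{lemma}\label{scale}
Let $\lambda>1$ and $\theta\in[0,2]$. If $(U,Y,q,\mu)\in{\cal A}_\sigma(J,\ell)$ has mass $m$, then
\[ U(x/\lambda),\qquad\lambda^{\theta-1}Y(x/\lambda),\qquad\lambda^{\theta-2}q(x/\lambda),\qquad
 \lambda\,\mu(\,\cdot\,/\lambda) \]
is a state in ${\cal A}_{\lambda\sigma}(\lambda^\theta J,\lambda^{\theta-1}\ell)$ of mass $\lambda m$.
If $\theta=1$ and $J>0$, then $I(\lambda J,\ell)<\lambda m$. Furthermore, a state remains a state
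if $\ell$ is increased, or if $Y$ and $q$ are multiplied by the same number in $]0,1[$.
\end{lemma}
\pf By homogeneity of $\Gamma$ the new $b$ is $b(x/\lambda)$. We have to show that the new $w$
at $\lambda x$ is at most $w(x)/\lambda$. For $w_f$ this follows from $\theta\le 2$. For $w_m$ it follows from
\[ \lambda\frac d{d\lambda}\Big(\lambda^2E(\lambda^{\theta-4}j,\lambda^{\theta-2}k)\Big)
 =-\lambda^2\big(\theta p+(2-\theta)S\big)\le 0, \]
see (\ref{ident}). If $\theta=1$, the inequality is strict where $q>0$, and Lemma \ref{reduce}(a)
lowers the mass further. The last claim holds because $E_j\ge 0\ge E_k$.
\epf

\begin{lemma}\label{compact}
Let $(U_n,Y_n,q_n,\mu_n)$ be states with the same $\ell$, bounded masses, $U_n\ge-\sigma$ and $q_n\le\sigma$.
Suppose that for each $R$ we have $q_n=0$ on $\{|x|\le R\}\setminus Q_\sigma$ for large $n$.
Then along a subsequence $q_n{\bf 1}_{Q_\sigma}\to q$ weakly and $\mu_n\to\mu$ vaguely,
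where $(U,Y,q,\mu)\in{\cal A}_\sigma(\int q,\ell)$ for some $U$ and $Y$.
\end{lemma}
\pf We may assume that $U_n\to U$ weakly in ${\cal H}$ and a.e., and that $Y_n\to Y$ weakly in $L^2(\rho^{-3}dx)$.
The second constraint in (\ref{constr}) passes to the limit. By Lemma \ref{kernel},
$b_n\to b$ in $L^1_{\rm loc}(\HH)$. The integrand $w\ge 0$ is continuous in all its arguments
and convex in $(\nabla U,Y,q)$. Hence (T5) gives $\int\phi w\le\liminf\int\phi\,d\mu_n=\int\phi\,d\mu$
for $0\le\phi\in C_0^\infty(\HH)$.
\epf

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A variational inequality}\label{varin}

We write ${\cal D}=\dv(Ws^{-2}\nabla\,\cdot\,)$.

\begin{lemma}\label{EL}
Suppose that a state has the least mass among all states in ${\cal A}_\sigma(J,\ell)$ with the same $q$.
Then $\mu=w\,dx$, $N\le 1$, and $Y=-W\nabla\omega/(2s^2)$ for a function $\omega\ge 0$. We have
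\begin{equation}\label{eqs}
 \Delta W=VW,\qquad{\cal D}\omega=-8q,\qquad\dv(W\nabla\nu)\le\kappa,
\end{equation}
with equality where $U>-\sigma$. The functions $U$, $B$, $\omega$ are $C^1$ up to the axis and
in $W^{2,t}_{\rm loc}$ for all $t<\infty$. Moreover,
\begin{equation}\label{decay}
 U={\cal O}(|x|^{-1}),\qquad B-1={\cal O}(|x|^{-2}),\qquad\omega={\cal O}(|x|^{-3}),
\end{equation}
with a gain of one power for each derivative.
\end{lemma}
\pf We use Lemma \ref{reduce}. Variations $\phi\ge 0$ give the inequality in (\ref{eqs}).
The variation $\phi=-\min\{\nu_+,1\}$ is admissible, as $U>0$ where $\nu>0$. It gives $\nu\le 0$.
Hence $U$ is bounded, and so is $V$. Put $F=\kappa-VW+\partial_\rho B$. The variations
$\pm\phi\min\{(U+\sigma)/\eps,1\}$ with $\phi\ge 0$ are admissible as well, and for $\eps\to 0$ we obtain
\begin{equation}\label{LSt}
 F\,{\bf 1}_{\{U>-\sigma\}}\le\dv(W\nabla U)\le F.
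\end{equation}
Variations $Z=\nabla^\perp\chi$ with $\chi\in C_0^\infty(\HH)$ show that $WY/X^2=-\frac12\nabla\omega$
for some $\omega$, and $\int\rho^3|\nabla\omega|^2<\infty$. We view $\omega$ as a function on $\R^5$,
with $\rho$ the radius in $\R^4$. The axis has zero capacity, so we can normalize $\omega\in\dot H^1(\R^5)$.
By (\ref{constr}), $\omega$ solves a uniformly elliptic equation in divergence form on $\R^5$,
with coefficient $e^{-4U}/B$ and bounded source $8q/\rho^3$.
Thus $\omega$ is H\"older continuous and $0\le\omega\le C(1+|x|)^{-3}$ \cite{LSW}.

On $\R^3$, (\ref{LSt}) says that $\dv_{\R^3}(B\nabla U)$ is bounded in modulus by
$C\rho^2|\nabla\omega|^2+C(1+|x|)^{-4}$. Caccioppoli's inequality shows that the integral of
$\rho^2|\nabla\omega|^2$ over a ball of radius $r$ in $\R^3$ is locally ${\cal O}(r^{1+\vartheta})$ with $\vartheta>0$.
Here one uses the inequality in the plane if $r\le\rho/4$ at the centre, and in $\R^5$ otherwise.
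By Morrey's estimate $U$ is H\"older continuous. Then $\omega\in C^{1,\vartheta}$, and in turn
$U,\omega\in W^{2,t}_{\rm loc}$. The same argument applies to $U(Rx)$ and $R\omega(Rx)$ on a fixed annulus,
uniformly for large $R$. It yields $\nabla\omega={\cal O}(|x|^{-4})$, and then $U={\cal O}(|x|^{-1})$.
So the obstacle is not touched for large $|x|$, and Schauder estimates complete the proof.
\epf

For such a state we define
\[ \Omega=\mathop{\rm ess\,sup}_{\{q>0\}}\,(sy+\omega),\qquad\psi=\Omega-\omega. \]
Testing ${\cal D}\omega=-8q$ with $(\omega-\Omega)_+$ shows that $0\le\psi\le\Omega$.
Since $\ell s=Nk$ and $ky\ge 1$, we also have
\begin{equation}\label{onsupp}
 s<sy\le\psi\quad\mbox{and}\quad N\le Nky\le\ell\Omega\qquad\mbox{a.e.\ on }\{q>0\}.
\end{equation}
Given $\hat q$, we may take $Z=(4\int_0^\rho\hat q\,d\rho',0)$ in Lemma \ref{reduce}(b).
Then the derivative of the mass is
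\begin{equation}\label{qvar}
 \int(sy+\omega)\,\hat q.
\end{equation}
Lemma \ref{lin} and (\ref{dom}) give $\int\rho|\nabla\log B|^2\le 8\int w_m$, and
$\int\rho|\nabla U|^2\le 4\int w_f$ by definition. Since $\log(\rho s)=2U+\log B$, the Cauchy-Schwarz
inequality and (\ref{ident}) yield
\begin{equation}\label{energy}
 \int\rho|\nabla\nu|^2\le 12m,\qquad\int\rho|\nabla\log(\rho s)|^2\le 24m,\qquad\int\kappa\le 8m.
\end{equation}

Next we bound $\Omega$. For later use we include a perturbation $\Phi=\Phi(q)$ with $0\le\Phi\le 2J$ on
${\cal A}(J,\ell)$, which satisfies
\begin{equation}\label{Phi}
 |\Phi(q)-\Phi(q')|\le\|q-q'\|_*,\qquad\Phi(q)\le\Phi\big(\lambda^{-1}q(\cdot/\lambda)\big)+C_0(\lambda-1)
\end{equation}
for $1\le\lambda\le 2$. Until Section \ref{stab} only $\Phi=0$ is needed.

\begin{lemma}\label{mult}
Let $\delta\ge 0$. For large $\sigma$, the functional $m-\delta\Phi$ attains its minimum $\tilde I(\sigma)$
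on ${\cal A}_\sigma(J,\ell)$. If $\tilde I$ is differentiable at $\sigma$, then every minimizer satisfies
\[ \Omega J\le m+\sigma|\tilde I'(\sigma)|+\delta(J+C_0). \]
There are arbitrarily large such $\sigma$ for which $\sigma|\tilde I'(\sigma)|$ is as small as we please.
\end{lemma}
\pf The class is non-empty for large $\sigma$, by Lemma \ref{reduce}(a) with $U=0$ and $Y=(4\int_0^\rho q\,d\rho',0)$.
A minimizer exists by Lemma \ref{compact}, and Lemma \ref{EL} applies to it.
Choose a set $A\subset\{q>0\}$ of positive measure on which $sy+\omega\ge\Omega-\eps$, and let
$\hat q=-q{\bf 1}_A/\int_Aq$. By (\ref{qvar}) we obtain states in ${\cal A}_\sigma(J-t,\ell)$ of mass
at most $m-t(\Omega-\eps)+o(t)$. We scale them with $\theta=1$ and $\lambda=J/(J-t)$. Together with (\ref{Phi}) this gives
\[ \tilde I(\lambda\sigma)\le\tilde I(\sigma)+\frac tJ\big(m-(\Omega-\eps)J+\delta(J+C_0)\big)+o(t). \]
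Now let $t\to 0$ and $\eps\to 0$. The last claim holds since $\tilde I$ is monotone and bounded;
this device is due to Struwe \cite{St}.
\epf

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Estimates that do not depend on the cap}\label{apriori}

In this section and the next we fix $J,\ell,M>0$ and $M_1$ such that
\begin{equation}\label{setting}
 J\ge 32M^2,\qquad I\le M<M_1\le 1.01M,\qquad M_1<J/\ell.
\end{equation}
Such $M$ and $M_1$ exist under the hypotheses of Theorem \ref{thm1}.
We call a state in ${\cal A}_\sigma(J,\ell)$ \emph{balanced} if it satisfies the hypothesis of Lemma \ref{EL},
$m\le M_1$ and $\Omega\le M_1/J$. Unless stated otherwise, the constants $c,C>0$ in this section
depend only on $M$, $J$ and the matter model.

\begin{lemma}\label{axis}
For a balanced state there is $\rho_1\in[M,31M]$ such that $\Xi=s^2-\psi^2\ge c$ for $\rho\le\rho_1$.
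In particular, $q=0$ for $\rho\le\rho_1$.
\end{lemma}
\pf Let $\zeta=\log(\rho s)$ and $g(\rho)=\sup_z|\zeta(\rho,z)|$. Then $g^4\le 2\int|\zeta|^3|\partial_z\zeta|\,dz$.
By (T4) and (\ref{energy}), with norms taken on $\R^3$,
\[ \int_0^\infty g^4\rho\,d\rho\le\frac1\pi\|\zeta\|_6^3\,\|\nabla\zeta\|_2
 \le\frac{4}{3\sqrt3\,\pi^3}(48\pi m)^2<565\,m^2<577M^2. \]
On the other hand, with $l=\log 31$,
\[ \int_M^{31M}\log^4\Big(\frac{31M}\rho\Big)\rho\,d\rho
 =\Big(\frac34\cdot31^2-\frac{l^4}2-l^3-\frac{3l^2}2-\frac{3l}2-\frac34\Big)M^2>587M^2. \]
Hence $g(\rho_1)\le\log(31M/\rho_1)$ for some $\rho_1\in[M,31M]$. This means that $s\ge 1/(31M)$ on the whole
line $\rho=\rho_1$, whereas $0\le\psi\le\Omega\le 1.01/(32M)<1/(31M)$.

Next we show that ${\cal D}\Xi\le 0$. From $\log s=2\nu-\log W$, (\ref{eqs}) and (\ref{ident}) we get
\[ \dv(W\nabla\log s)\le 2\kappa-VW=\frac{W|\nabla\psi|^2}{s^2}+8\pi We^{2a}(E+S)
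 \le\frac{W|\nabla\psi|^2}{s^2}+8syq. \]
Also ${\cal D}(s^2)=2\dv(W\nabla\log s)$ and ${\cal D}(\psi^2)=2W|\nabla\psi|^2/s^2+16\psi q$. Therefore
\[ {\cal D}\Xi\le 16\,(sy-\psi)\,q\le 0 \]
by (\ref{onsupp}). We have $s\to\infty$ uniformly as $\rho\to 0$, and $\rho s\to 1$ as $|x|\to\infty$.
The minimum principle in the strip $0<\rho<\rho_1$ thus gives $\Xi\ge(31M)^{-2}-\Omega^2\ge c$.
Finally, $\Xi<0$ a.e.\ on $\{q>0\}$ by (\ref{onsupp}).
\epf

\begin{lemma}\label{lapse}
A balanced state satisfies $N\ge c$ everywhere.
\end{lemma}
\pf Fix $x_0=(\rho_0,z_0)$ with $\rho_0\ge M$. Let $D_r$ be the disc of radius $r$ about $x_0$,
and $D=D_{M/5}$. On $D$ the ratio $\rho/\rho_0$ lies in $[0.8,1.2]$.
The functions $U$ and $\log B$ are bounded in ${\cal H}$, hence in $H^1(D)$.
By (T1), $e^{|U|}$ and $1/B$ are bounded in $L^t(D)$ for every $t<\infty$.

\underline{Step 1:} The matter terms. For $x\in D_{M/10}$, Lemma \ref{kernel} gives
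\begin{equation}\label{bup}
 2b(x)\le C+\frac5{\pi M}\int_D\log\frac M{|x-x'|}\,d\mu(x').
\end{equation}
We have $5m/(\pi M)<1.61$ and $1.2\cdot 1.61<2$. As in \cite{BM}, Jensen's inequality shows that $e^{2b}$
is bounded in $L^{1.2}(D_{M/10})$. By (\ref{ident}), (\ref{onsupp}) and $\ell\Omega<1$,
\begin{equation}\label{src}
 e^{2a}yj\le Ce^{2b+2U}N^{-d},\qquad q\le 2\pi\ell\rho\,e^{-U}e^{2a}yj,
\end{equation}
and $\ell<J/M$. Hence $e^{2a}E$, $V$ and $q/\rho_0$ are bounded in $L^{1.1}(D_{M/10})$.
Now $\Delta\log B\le V+\rho^{-2}$, so (T2) applied to $-\log B$ gives $B\ge c$ on $D_{M/20}$.

\underline{Step 2:} The twist term. We use Widman's hole filling \cite{Wi}. Let
$T(r)=\int_{D_r}|\nabla\omega|^2/s^2=4\int_{D_r}|Y|^2/X^2\le C$. For $r\le M/40$ let $A=D_{2r}\setminus D_r$,
and let $\bar\omega$ be the mean of $\omega$ on $A$. We test ${\cal D}\omega=-8q$ with $\eta^2(\omega-\bar\omega)$,
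where $\eta$ is a cut-off function, and divide by $\rho_0$. This gives
\[ T(r)\le\frac C{r^2}\int_A\frac{(\omega-\bar\omega)^2}{s^2}+Cr^{2/11}. \]
By $\|\omega-\bar\omega\|_{L^4(A)}\le C\|\nabla\omega\|_{L^{4/3}(A)}$ and H\"older's inequality, the first term is at most
\[ Cr^{-2}\,\|s^{-2}\|_{L^2(A)}\,\|s^2\|_{L^2(A)}\,\big(T(2r)-T(r)\big)\le C\big(T(2r)-T(r)\big). \]
In the last step (T1) was applied to $\log s$. Thus $T(r)\le\frac C{C+1}T(2r)+Cr^{2/11}$.
Iteration and Step 1 yield $\int_{D_r}\kappa/\rho_0\le Cr^\vartheta$ for some $\vartheta>0$.

\underline{Step 3:} The lapse for $\rho\ge M$. We apply (T2) to $-\nu\ge 0$ on $D_{M/40}$, using (\ref{eqs}).
The integral of $\kappa/\rho_0$ over $D_r$ is at most the geometric mean of $Cr^\vartheta$ and $\int_D\kappa/\rho_0$. Hence
\begin{equation}\label{nubd}
 |\nu(x_0)|\le C\Big(\frac1{\rho_0}\int_D\rho\,\nu^6\Big)^{1/6}+C\Big(\frac1{\rho_0}\int_D\kappa\Big)^{1/2}\le C
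\end{equation}
by (\ref{energy}) and (T4).

\underline{Step 4:} The strip $\rho<\rho_1$. There $q=V=0$, so $\dv(W\nabla\log W)=0$ and ${\cal D}\Xi=-2\beta$, where
$\beta=W|\nabla\psi|^2/s^2-\dv(W\nabla\log s)\ge 0$. For $X\Xi=W\Xi/s$ a direct calculation gives
\[ \dv\big(W\nabla\log(X\Xi)\big)=\beta\Big(1-\frac{2s^2}\Xi\Big)
 -\frac W{s^2}\Big|\frac{\psi\nabla\Xi}\Xi-\nabla\psi\Big|^2\le 0. \]
By Lemma \ref{axis}, $cN^2\le X\Xi\le N^2$ in the strip. So $\log(X\Xi)$ is bounded below, and it is at least $-C$
for $\rho=\rho_1$ and for large $|z|$. We apply the minimum principle to
$\log(X\Xi)-\eps\log(W/(31M))$, which tends to $+\infty$ at the axis, and let $\eps\to 0$. This shows that $N^2\ge X\Xi\ge c$.
\epf

In particular $U\ge\nu\ge-C$, so the obstacle for $U$ is not touched if $\sigma$ is large.

\begin{cor}\label{support}
There is a constant $C_1$, which may also depend on $\ell$ and $M_1$, such that for all large $\sigma$ and all
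balanced states we have $U\ge-C_1$ and $q\le C_1$. Moreover, $\supp q$ lies in $\{M\le\rho\le C_1\}$ and
is covered by at most $C_1$ discs of radius $M$.
\end{cor}
\pf Let $x_0\in\supp q$. By (\ref{onsupp}), $|\nu(x_0)|\ge\log(J/(\ell M_1))>0$. Then (\ref{nubd}) implies
$\int_D(\rho\nu^6+\kappa)\ge c\rho_0$, whereas the integral over $\HH$ is bounded.
This bounds $\rho_0$, and also the number of disjoint discs $D$ with centres in $\supp q$.
A maximal disjoint family, with the radii enlarged to $M$, covers $\supp q$.

On $D_{M/20}$ the functions $W$ and $s$ are now bounded above and below, and (\ref{eqs}) holds with equality.
We apply (T3) to $W$, to $\omega$ and then to $\nu$. It follows that $w$ is bounded in $L^t$ on a smaller disc about $x_0$,
for some $t>1$. Hence $b\le C$ near $x_0$ by (\ref{bup}). Since $U\le-\log B\le C$, the bound for $q$ follows from (\ref{src}).
\epf

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
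\section{Existence of a minimizer}\label{exist}

It remains to exclude that the matter splits along the axis. This is done by the usual
subadditivity argument \cite{Li}.

\begin{theorem}\label{conv}
Assume (\ref{setting}). Consider balanced states in ${\cal A}_{\sigma_n}(J,\ell)$ with $\sigma_n\to\infty$
and masses tending to $I$. Then there is a minimizer in ${\cal A}(J,\ell)$ whose density $q_0$ satisfies
$\|q_n-q_0\|_*\to 0$, up to a subsequence and translations in $z$.
\end{theorem}
\pf We use Corollary \ref{support} and pass to a subsequence. Then there are a fixed $\sigma$ and finitely many sequences
$(z_n^i)$, whose mutual distances tend to infinity, such that $U_n\ge-\sigma$, $q_n\le\sigma$ and
$\supp q_n\subset\bigcup_i(Q_\sigma+(0,z_n^i))$. For each $i$ we apply Lemma \ref{compact} to the states
translated by $z_n^i$. The limits have masses $m_i$ and angular momenta $J_i$ with
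\[ \sum_im_i\le I,\qquad\sum_iJ_i=J. \]
If $J_i=J$, then $m_i\ge I$. If $0<J_i<J$, then $m_i>IJ_i/J$ by Lemma \ref{scale}.
Hence exactly one $J_i$ equals $J$ and the others vanish. The corresponding limit is a minimizer.
On $Q_\sigma$, weak convergence implies convergence in $\|\cdot\|_*$, and the rest of $q_n$ tends to zero in $L^1$.
\epf

\begin{cor}\label{exmin}
Assume (\ref{setting}). Then $I$ is attained. Every minimizer is balanced in ${\cal A}_\sigma(J,\ell)$ for all large $\sigma$,
and it satisfies $\Omega\le I/J$.
\end{cor}
\pf Lemma \ref{mult} with $\delta=0$ provides a sequence to which Theorem \ref{conv} applies.
Once $I$ is attained, $\tilde I(\sigma)=I$ for large $\sigma$, and Lemma \ref{mult} gives the bound for $\Omega$.
\epf

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The minimizer is a stationary solution}\label{stat}

\pfof{Theorem \ref{thm1}} In view of Corollary \ref{exmin}, Lemma \ref{lapse} and Lemma \ref{data}, it remains to show
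that a minimizer solves the equations. Since $\sigma$ can be increased, (\ref{eqs}) holds with equality.

\underline{Step 1:} The matter. We take $\hat q={\bf 1}_{A'}/|A'|-q{\bf 1}_A/\int_Aq$ in (\ref{qvar}),
where $A\subset\{q>0\}$ and $A'\Subset\HH$ have positive measure. This shows that $sy+\omega\ge\Omega$ a.e.,
with equality on $\{q>0\}$. As $y=y_0$ where $q=0$, we obtain
\begin{equation}\label{bern}
 j=P_y(\psi/s,k),\qquad p=P(\psi/s,k).
\end{equation}
Let $T$ be the energy-momentum tensor of the matter from Lemma \ref{matter}, in the frame of the normal
observers of (\ref{metric}). In case (F) it is that of a fluid with $hu_\varphi=k\sqrt X=\ell$ and
$-hu_t=Nky+\ell\omega=\ell\Omega$. In case (V) we have $L=\sqrt Xv_3$ and ${\cal E}=N\langle v\rangle+\omega L$,
so $f$ is as stated in the theorem. It is a function of conserved quantities and hence solves the Vlasov equation.
Differentiating $p$ in (\ref{bern}) and using (\ref{ident}), we find
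\[ \nabla p+(E+p)\nabla\nu+(p-S)\nabla\log\sqrt X+\frac js\,\nabla\omega=0. \]
This is the meridional part of $\nabla^aT_{ab}=0$. The other two components hold by symmetry.

\underline{Step 2:} Regularity. By Lemma \ref{kernel}, $\alpha=G[4w/\rho-2\Delta_3U]$. Thus $\alpha=0$ on the axis, and
\begin{equation}\label{ham}
 -\Delta\alpha=-2\Delta_3U+|\nabla U|^2+\frac{|\nabla\omega|^2}{4s^2}+8\pi e^{2a}E.
\end{equation}
The right-hand side is ${\cal O}(|x|^{-4})$, so $\nabla\alpha\to 0$ at infinity. By (\ref{bern}) the matter terms
are H\"older continuous. Schauder estimates for (\ref{eqs}) and (\ref{ham}) show that $B,\nu,\omega,\alpha\in C^{2,\vartheta}$,
and that they are smooth outside $\supp q$. Near the axis $B$, $\nu$ and $\omega$ are smooth and even in $\rho$.

\underline{Step 3:} The field equations. The three equations (\ref{eqs}) are the $tt$, $t\varphi$ and $\varphi\varphi$
components of ${\rm Ric}=8\pi(T-\frac12g\,{\rm tr}\,T)$, and (\ref{ham}) is the Hamiltonian constraint; see \cite{Ba,Go}.
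The mixed components vanish by the symmetry $(t,\varphi)\mapsto(-t,-\varphi)$.
Hence the difference $\Theta$ of the Einstein tensor and $8\pi T$ is a trace-free tensor on $\HH$.
It is divergence-free by Step 1 and the Bianchi identity. With $\partial=\frac12(\partial_\rho-i\partial_z)$,
this means that ${\cal Q}=W\Theta(\partial,\partial)=W{\rm Ric}(\partial,\partial)$ is holomorphic. Explicitly,
\[ {\cal Q}=2\,\partial W\,\partial\alpha-\rho\big(\partial^2B+4\,\partial B\,\partial U+2B(\partial U)^2\big)
 +\frac{W(\partial\omega)^2}{2s^2}. \]
On the axis ${\cal Q}=\frac12B\,\partial_\rho\alpha$ is real, and ${\cal Q}\to 0$ at infinity by (\ref{decay}).
By reflection and Liouville's theorem ${\cal Q}=0$, so all field equations hold.
In addition $\partial_\rho\alpha=0$ on the axis. Hence the even extension of $\alpha$ solves (\ref{ham}) and is smooth
near the axis. Since $\alpha={\cal O}(\rho^2)$, the metric is smooth across the axis.

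\underline{Step 4:} Asymptotics. From ${\cal Q}=0$ we get $\nabla\alpha={\cal O}(\rho|x|^{-4})$ and $\alpha={\cal O}(|x|^{-2})$.
So the solution is asymptotically flat and $\int\rho\Delta\alpha=0$. As $\Delta_3U={\cal O}(|x|^{-4})$, we have
$U=-m'/|x|+o(|x|^{-1})$, where $m'$ is the ADM mass. Multiplying (\ref{ham}) by $\rho$ and integrating
gives $4m=2\int\rho\Delta_3U=4m'$. The Komar angular momentum is $\int q=J$.
\epf

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Stability}\label{stab}

A general minimizing sequence does not obey the estimates of Section \ref{apriori}.
We replace it by one that does, following the selection principle of Cicalese and Leonardi \cite{CL}.
\medskip

\pfof{Theorem \ref{thm2}} Let ${\cal M}$ be the set of the densities of all minimizers.
If the claim fails, then by Lemma \ref{data} there are $\eps>0$ and states in ${\cal A}(J_n,\ell_n)$ such that
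$J_n\to J$, $\ell_n\to\ell$, $\limsup m_n\le I$, and $q_n$ has distance at least $\eps$ from ${\cal M}$.

By Theorem \ref{conv} and Corollary \ref{exmin}, ${\cal M}$ is compact up to translations.
Choose finitely many elements of ${\cal M}$ whose translates are $\eps/2$-dense in ${\cal M}$,
and let $\Phi(q)$ be the distance from $q$ to the set of these translates. Then $\Phi\le\eps/2$ on ${\cal M}$ and $\Phi(q_n)\ge\eps$.

We check the second condition in (\ref{Phi}). Write $q^\lambda=\lambda^{-1}q(\cdot/\lambda)$.
If $q_0$ is one of the translates, then $\|q-q_0^{1/\lambda}\|_*\le\|q^\lambda-q_0\|_*$.
Moreover, $q_0^{1/\lambda}$ is within $C_0(\lambda-1)$ of another translate of $q_0$, since the finitely many supports are bounded.

Next we apply Lemma \ref{scale} with $\theta=1/2$ and suitable $\lambda_n\downarrow 1$, and then we increase $\ell$ and decrease $q$.
In this way we may assume that the states belong to ${\cal A}(J,\ell)$, that $m_n\to I$ and that $\liminf\Phi(q_n)\ge\eps$.
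Put $\delta_n=\sqrt{m_n-I}+1/n$. Choose $\sigma_n\ge n$ such that the $n$-th state lies in ${\cal A}_{\sigma_n}$ and
$\sigma_n|\tilde I'(\sigma_n)|\le 1/n$ in Lemma \ref{mult}, applied with $\delta=\delta_n$.
Let $\tilde m_n$ and $\tilde q_n$ belong to a minimizer of $m-\delta_n\Phi$ on ${\cal A}_{\sigma_n}$. Then
\[ I-\delta_n\Phi(\tilde q_n)\le\tilde m_n-\delta_n\Phi(\tilde q_n)\le m_n-\delta_n\Phi(q_n). \]
Hence $\tilde m_n\to I$ and $\Phi(\tilde q_n)\ge\Phi(q_n)-\delta_n$. By Lemma \ref{mult} the new states are balanced for large $n$.
So Theorem \ref{conv} yields $\liminf\Phi(\tilde q_n)\le\eps/2$, which is a contradiction.
\epf

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{On the binding-energy condition}\label{becsect}

Since $w_m$ is non-increasing in $b$, we obtain a state from $(U,Y,q)$ if we take $\mu=w\,dx$ with $b$ replaced by ${\cal L}U$.
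By (\ref{dom}) this gives
\begin{equation}\label{trial}
 I\le\int w_f+\frac1\ell\int e^U\,ky\,q,\qquad y\mbox{ evaluated at }b={\cal L}U.
\end{equation}

\begin{lemma}\label{bec1}
Under the assumption of Theorem \ref{thm3}(a), $I(J,\ell)<J/\ell$ for all $J,\ell>0$.
\end{lemma}
\pf Fix $g,U_0\in C_0^\infty(\HH)$ with $g\ge 0$, $\int g=1$ and $U_0=1$ on $\supp g$. Let $Y_0=(4\int_0^\rho g\,d\rho',0)$ and
\[ U=-\frac\tau R\,U_0(x/R),\qquad Y=\frac JR\,Y_0(x/R),\qquad q=\frac J{R^2}\,g(x/R). \]
As $R\to\infty$, $\int w_f=c_0\tau^2/R+{\cal O}(R^{-3})$, where $c_0$ depends only on $U_0$. On $\supp q$ we have $k={\cal O}(R^{-1})$ and
$n\le j/k={\cal O}(R^{-3})$. Hence $h=1+o(1/R)$ and $ky=\sqrt{h^2+k^2}=1+o(1/R)$. Now (\ref{trial}) gives
$I\le J/\ell+(c_0\tau^2-\tau J/\ell+o(1))/R$, and we take $\tau>0$ small.
\epf

\begin{lemma}\label{bec2}
Let $\Lambda>0$ and $\eps\in\,]0,1[$. Then $I(\Lambda M^2,\eps\Lambda M)<M$ for large $M$, for both matter models.
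\end{lemma}
\pf Let $x_R=(2R,0)$ and $r_0=Re^{-R^2}$. Let $g$ be constant on $D_{r_0}(x_R)$, zero elsewhere, and $\int g=1$.
Let $U_0=\log(\eps/4)$ on this disc and $U_0=0$ outside $D_R(x_R)$, with $U_0$ affine in $\log|x-x_R|$ in between.
We solve $\dv Y_0=4g$ by a sum of two fields. The first is radial, is supported in $D_R(x_R)$, and spreads $g$ uniformly over this disc.
It is bounded by $C/\max\{|x-x_R|,r_0\}$. The second is horizontal, is supported in $\{\rho\ge R,\,|z|\le R\}$, and is bounded by $C/R$. Put
\[ U=U_0(x/M),\qquad Y=\Lambda M\,Y_0(x/M),\qquad q=\Lambda g(x/M). \]
As $M\to\infty$, $j\to 0$ uniformly while $k(Mx)$ does not change. So $ky\to\sqrt{1+k^2}\le 1+k$, and (\ref{trial}) yields
\[ \limsup_{M\to\infty}\frac IM\le\frac14\int\Big(\rho|\nabla U_0|^2+\frac{\Lambda^2|Y_0|^2}{\rho^3}\Big)
 +\int\Big(\frac{e^{U_0}}\eps+\frac\Lambda\rho\Big)g\le\frac14+\frac{C(\eps,\Lambda)}R. \]
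It remains to choose $R$ large.
\epf

\pfof{Theorem \ref{thm3}} Fix $M$ and $J\ge 32M^2$. Lemma \ref{scale} with $\theta=0$ gives
$I(J,\ell)\le I(J,\ell/\lambda)\le\lambda I(J,\ell)$ for $\lambda\ge 1$, so $I$ is continuous in $\ell$.
By Lemmas \ref{bec1} and \ref{bec2}, the set of all $\ell<J/M$ with $I(J,\ell)\le M$ is non-empty,
and in case (b) it contains $\eps J/M$. For each $\ell$ in this set, Corollary \ref{exmin} provides a minimizer.
By Lemma \ref{lapse} and (\ref{onsupp}) it satisfies
\[ c\le N\le\ell M/J\quad\mbox{on }\supp q, \]
where $c$ does not depend on $\ell$. Hence the set has a positive least element $\ell$, and there $I(J,\ell)=M$.
In case (b) it follows that $N\le\eps$ on $\supp q$.

Suppose that there is no ergoregion, i.e., $\omega\le s$ everywhere. Let $\kappa_m=4\pi We^{2a}(E+S+2p)$. Then $\kappa_m\ge 2sq$, since $E\ge j$.
Integrating (\ref{eqs}) and using $\nu\sim-M/|x|$, we obtain
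\[ 2M=\int\kappa=4\int\omega q+\int\kappa_m\le 3\int\kappa_m. \]
On the other hand, (\ref{energy}) gives
\[ \log\frac1\eps\int\kappa_m\le-\int\nu\kappa=\int W|\nabla\nu|^2\le 12M. \]
Therefore $\log(1/\eps)\le 18$.
\epf

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Some technical results}\label{tech}

\subsection{The Green's function}

With $\bar x'=(-\rho',z')$ we have $G(x,x')=\frac1{2\pi}\log(|x-\bar x'|/|x-x'|)$, and we write $G[F]=\int G(\cdot,x')F(x')\,dx'$.

\begin{lemma}\label{kernel}
\begin{itemize}
\item[(a)] For $x\in\HH$, $\Gamma(x,\cdot)$ extends continuously to the axis, and $0\le\Gamma\le 1/(\pi|x-x'|)$.
If $\mu_n\to\mu$ vaguely with bounded masses, then ${\cal G}\mu_n\to{\cal G}\mu$ in $L^1_{\rm loc}(\HH)$.
\item[(b)] $|{\cal L}U(x)|\le C\rho^{-1/2}\|U\|_{L^6(\R^3)}$. In particular, $U\mapsto{\cal L}U(x)$ is weakly continuous on ${\cal H}$.
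\item[(c)] If $U\in W^{2,t}_{\rm loc}(\R^3)$ for all $t<\infty$ and $\nabla^iU={\cal O}(|x|^{-\tau-i})$ for $i\le 2$ and some $\tau>1/2$,
then $G[-2\Delta_3U]=2U+{\cal L}U$.
\end{itemize}
\end{lemma}
\pf (a) The bound follows from $|x-\bar x'|\le|x-x'|+2\rho'$. On the axis, $\Gamma$ is the Poisson kernel.
For the convergence, truncate $\Gamma$ at a large height. The truncated kernel is continuous and vanishes at infinity,
and the error is uniformly small in $L^1_{\rm loc}$.

(b) For $|x-x'|\le\rho/2$ we have $|\partial_{\rho'}\Gamma|\le C/(\rho|x-x'|)$. Otherwise we write
$G=\frac1{2\pi}\,{\rm artanh}(2\rho\rho'/\Sigma)$ with $\Sigma=\rho^2+\rho'^2+(z-z')^2$.
Then $2\rho\rho'/\Sigma\le 12/13$, and so $|\partial_{\rho'}\Gamma|\le C\rho\rho'/\Sigma^2$.
Hence $\int|\partial_{\rho'}\Gamma|^{6/5}\rho'^{-1/5}dx'\le C\rho^{-3/5}$, and H\"older's inequality applies.

(c) $G[-\Delta U]$ equals $U$ minus the Poisson integral of $U(0,\cdot)$. Integration by parts shows that
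$G[-\partial_\rho U/\rho]$ equals this Poisson integral plus $\frac12{\cal L}U$.
\epf

\begin{lemma}\label{lin}
Let $V\ge 0$ be in $L^2$ with compact support in $\HH$. There is a unique continuous solution $W=\rho B$ of $W=\rho-G[VW]$,
and it depends continuously on $V$. We have $0<B\le 1$ on $\overline\HH$. Near the axis $B$ is smooth and even in $\rho$, and
$\nabla^i(B-1)={\cal O}(|x|^{-2-i})$. Furthermore,
\[ \int\rho|\nabla\log B|^2\le\int\rho V. \]
If finite signed measures satisfy $\eta+\rho V{\cal G}\eta\,dx=\xi$, then $\eta(\overline\HH)=\int B\,d\xi$.
If in addition $\xi\in L^1$, then $|{\cal G}\eta|\le{\cal G}|\xi|$.
\end{lemma}
\pf The operator $W\mapsto G[VW]$ is compact on $C(\supp V)$. The maximum principle for $-\Delta+V$ gives uniqueness,
hence existence and continuous dependence, and it gives $0<W\le\rho$. Outside $\supp V$ the function $B$ is harmonic on $\R^4$,
with $\rho$ the radius in $\R^3$. This yields the behaviour at the axis and at infinity. Next we integrate
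\[ \dv(\rho\nabla\log B)+\partial_\rho\log B+\rho|\nabla\log B|^2=\rho V \]
and note that $\int\partial_\rho\log B=-\int_{\rho=0}\log B\,dz\ge 0$. By Fubini's theorem,
\[ \int B\,d\xi=\int B\,d\eta+\int VW{\cal G}\eta=\int\big(B+G[VW]/\rho\big)\,d\eta=\eta(\overline\HH). \]
Finally, ${\cal G}\eta+G[V{\cal G}\eta]={\cal G}\xi$, and the Green's function of $-\Delta+V$ lies between $0$ and $G$.
\epf

\subsection{Standard estimates}

Besides the De Giorgi, Morrey, Schauder and $L^t$ estimates \cite{GT}, we have used the following results.
In (T2) and (T3), $c$ is a measurable function on the disc $D_R(x_0)\subset\R^2$ that is bounded above and below by positive constants.

\begin{itemize}
\item[(T1)] (Trudinger, see \cite{GT}.) If $\|\nabla v\|_{L^2(D_r)}\le A$ and $\bar v$ is the mean of $v$ on $D_r$, then
$r^{-2}\int_{D_r}e^{t|v-\bar v|}\le C(t,A)$ for all $t>0$.
\item[(T2)] (\cite{GT,LSW}.) If $v\ge 0$ is continuous, lies in $H^1$, and $-\dv(c\nabla v)\le F$ with $F\ge 0$, then
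\[ v(x_0)\le C\Big(R^{-2}\int_{D_R}v^6\Big)^{1/6}+C\int_0^R\Big(\int_{D_r}F\Big)\frac{dr}r. \]
\item[(T3)] (Meyers \cite{Me}.) If $v\in H^1$ and $\dv(c\nabla v)=F\in L^t$ with $t>1$, then for some $t'>2$ we have
$\|\nabla v\|_{L^{t'}(D_{R/2})}\le C(\|\nabla v\|_{L^2}+\|F\|_{L^t})$.
\item[(T4)] (Talenti \cite{Ta}.) On $\R^3$, $\|v\|_6^3\le\frac4{3\sqrt3\,\pi^2}\|\nabla v\|_2^3$.
\item[(T5)] (Ioffe \cite{Io}.) If $F(x,u,v)\ge 0$ is continuous and convex in $v$, then on a bounded domain $\int F(x,u,v)\,dx$ is
lower semicontinuous under strong $L^1$ convergence of $u$ and weak $L^1$ convergence of $v$.
\end{itemize}

\end{document}
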